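\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\fa}{\mathfrak a}
\newcommand{\de}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sv}{\mathsf v}
\newcommand{\rc}{\varrho_{\mathrm c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{{:}#1{:}}
\renewcommand{\rho}{\varrho}

\begin{document}
\title{The dilute Bose gas in the critical window: $\Phi^4_3$ theory and the equation of state for general interaction potentials}
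\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a three-dimensional Bose gas with a fixed repulsive, radial interaction of finite range, which may have a hard core. We take the dilute limit in the critical window, where the relative distance of the temperature from the critical temperature of the ideal gas is of order $\fa\rho^{1/3}$. We prove three results. First, on tori whose size is comparable to the length scale of the critical fluctuations, all correlation functions of the Gibbs state converge to those of the complex $\Phi^4_3$ measure. Second, the equation of state in the thermodynamic limit is given by the pressure of this field theory. Third, if the volume is sent to infinity after the dilute limit, the gas condenses strictly above the critical temperature of the ideal gas, with a shift that is at least linear in the scattering length $\fa$. The proof turns the Gibbs state into a classical field by a weak measurement, and follows the law of this field through a sequence of scales. Large fields are excluded on every scale by a maximum principle.
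\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Background and summary}

The ideal Bose gas condenses at a temperature that can be computed explicitly. The effect of a weak repulsion on this transition is much harder to determine, because expansions in the scattering length $\fa$ break down near the critical point. At density $\rho$ they fail in the \emph{critical window}, where the relative distance from the critical temperature is of order $\fa\rho^{1/3}$. Baym, Blaizot, Holzmann, Lalo\"e and Vautherin \cite{Baym} argued that in this window the gas is described by the classical complex $\Phi^4_3$ theory. They concluded that the critical temperature rises by a relative amount $c\,\fa\rho^{1/3}$ with a universal constant $c>0$. Simulations of the field theory give $c\approx1.3$ \cite{AM,KPS} and a universal equation of state \cite{PRS}.

The rigorous theory of the dilute gas does not yet resolve this window. In the thermodynamic limit, the correction to the free energy of first order in $\fa$ was established in \cite{Sei,Yin}, see also \cite{BBCD}. In the Gross--Pitaevskii (GP) limit, the transition was located to leading order in \cite{DS}. More precise upper bounds for the free energy in the GP limit are due to Boccato, Deuchert and Stocker \cite{BDS} and, for general potentials, to Caporaletti and Deuchert \cite{CD}, whose article is our starting point. These bounds contain a one-mode $\Phi^4$ theory for the condensate and a Bogoliubov correction for the other modes. For the mean-field gas this picture is justified in \cite{DNN}. The best available upper bounds for the relative shift of the critical temperature are of order $(\fa\rho^{1/3})^{1/2}$ \cite{SU,NNSS}, and they leave its sign open. A linear shift has been obtained within the quasi-free approximation \cite{NRS}. A proof of condensation in the thermodynamic limit at some positive temperature was recently announced in \cite{OAI}.

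A second line of research derives classical field theories from Bose gases on a fixed torus as the inverse temperature $\lambda$ tends to zero. Nonlocal theories were obtained in \cite{LNR,FKSS}, and the $\Phi^4_2$ theory in \cite{FKSS2}. Nam, Zhu and Zhu \cite{NZZ} derived the $\Phi^4_3$ measure for regular potentials of positive type whose range is at least $\lambda^\alpha$, with a small $\alpha>0$. Liang \cite{Liang} reached all $\alpha<1/26$. In these three-dimensional results each particle interacts with very many others at once. The gas is dilute only if $\alpha>1/2$, and a fixed potential corresponds to $\alpha=1$.

In this article we treat the case $\alpha=1$, for the class of potentials considered in \cite{CD}. We prove that the $\Phi^4_3$ theory describes the Gibbs state in finite volume and the equation of state in infinite volume. We also show that the shift of the transition, defined by finite-size scaling, is positive.

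\subsection{Notation}

We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of the small parameter, the volume and the scale under consideration. Further dependencies are indicated by subscripts. We set $\langle x\rangle=1+|x|$. A quantity is $O(g^\infty)$ if it is $O(g^k)$ for every $k$ as the small parameter $g$ tends to zero. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(g^\infty)$.

On the torus $\Lambda=\R^3/L\mathbb Z^3$ we use $\hat\phi(p)=L^{-3/2}\int_\Lambda e^{-\mathrm ip\cdot x}\phi(x)\de x$. The kernel on $\R^3$ of a Fourier multiplier $\Gamma(p)$ is $\check\Gamma(x)=(2\pi)^{-3}\int e^{\mathrm ip\cdot x}\Gamma(p)\de p$. By $\G_\Gamma$ we denote the complex Gaussian measure on $\Lambda$ with independent modes and $\E|\hat\phi(p)|^2=\Gamma(p)$. If $\Gamma(0)=\infty$, the zero mode carries the measure $L^{-2}\de\hat\phi(0)$ instead. The derivatives with respect to $\overline{\phi(x)}$ and $\overline{\hat\phi(p)}$ are written $\bar\partial_x$ and $\bar\partial_p$.

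\subsection{The Gibbs state, the pressure and the free energy}

Let $V:\R^3\to[0,\infty]$ be measurable, radial and compactly supported, with scattering length $\fa>0$. That is, the solution of $2\Delta f=Vf$ with $f\to1$ at infinity equals $1-\fa/|x|$ for large $|x|$. On the bosonic Fock space over $L^2(\Lambda)$ we consider
\[
\mathcal H=\bigoplus_{n\ge0}\Big(-\sum_{i=1}^n\Delta_i+\sum_{i<j}V(x_i-x_j)\Big).
\]
For unbounded $V$, the semigroup is the monotone limit of those for $\min\{V,k\}$. Let $\mathcal N$ be the number operator and $a_p^*,a_p$ the creation and annihilation operators of normalized plane waves. The partition function and the Gibbs state are
\[
Z_L(\mu)=\tr e^{-\beta(\mathcal H-\mu\mathcal N)},\qquad G=Z_L(\mu)^{-1}e^{-\beta(\mathcal H-\mu\mathcal N)}.
\]
The pressure and the free energy per volume in the thermodynamic limit are
\[
p(\beta,\mu)=\lim_{L\to\infty}\frac{\log Z_L(\mu)}{\beta L^3},\qquad f(\beta,\rho)=\sup_\mu\{\mu\rho-p(\beta,\mu)\}.
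\]

\subsection{The ideal Bose gas and the critical window}

The critical density of the ideal gas is $\rc(\beta)=\zeta(3/2)(4\pi\beta)^{-3/2}$. Its critical inverse temperature $\beta_{\mathrm c}(\rho)$ is defined by $\rc(\beta_{\mathrm c})=\rho$. We keep $V$ fixed, let $\beta\to\infty$, and parametrize the critical window by
\begin{equation}\label{eq:window}
\rho=\rc(\beta)+\frac{\theta}{\beta\xi},\qquad\xi=\frac{\beta}{8\pi\fa},\qquad\theta\in\R.
\end{equation}
This is a dilute limit, and $\fa\ll\rho^{-1/3}\ll\xi$. In terms of the temperature, \eqref{eq:window} reads
\begin{equation}\label{eq:shift}
\frac{\beta_{\mathrm c}(\rho)}{\beta}=1-\frac{256\pi^3}{3\zeta(3/2)^{4/3}}\,\theta\,\fa\rho^{1/3}+o(\fa\rho^{1/3}).
\end{equation}

\subsection{The classical field theory}

We define the $\Phi^4_3$ theory by its lattice approximation. Let $\ell>0$ and $\ell/\delta\in2\mathbb N$. For complex fields on $\delta\mathbb Z^3/\ell\mathbb Z^3$ and $m\in\R$, consider the probability measure
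\begin{equation}\label{eq:lattice}
\frac1{Z^\delta_\ell(m)}\exp\Big(-\delta^3\sum_x\big(|\nabla_\delta\Phi(x)|^2-m|\Phi(x)|^2+\tfrac12|\Phi(x)|^4\big)\Big)\prod_x\de\Phi(x).
\end{equation}
Here $\nabla_\delta$ is the difference gradient, and Fourier coefficients are defined with $\delta^3\sum_x$ in place of the integral. The dispersion relation is $E_\delta(p)=4\delta^{-2}\sum_i\sin^2(\delta p_i/2)$, and we set $E_0(p)=p^2$. The variance of the massless free field is $I_\delta=(2\pi)^{-3}\int_{[-\pi/\delta,\pi/\delta]^3}E_\delta(p)^{-1}\de p=I_1/\delta$.

\begin{proposition}\label{prop:classical}
There are numbers $m_\delta$, independent of $\ell$, such that the following holds for all $\ell>0$ and $r\in\R$.
\begin{enumerate}
\item As $\delta\to0$, the Fourier coefficients of $\Phi$ under \eqref{eq:lattice} with $m=m_\delta+r$ converge jointly in law and with all moments. We denote the limiting law by $\nu_{\ell,r}$.
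\item The limit
\[
P_\ell(r)=\lim_{\delta\to0}\Big[\ell^{-3}\log\frac{Z^\delta_\ell(m_\delta+r)}{Z_\ell^\delta(m_\delta)}-rI_\delta\Big]
\]
exists, and $P_\ell'$ is an increasing bijection of $\R$. We denote its inverse by $r_\ell(\theta)$.
\item The limit $P(r)=\lim_{\ell\to\infty}P_\ell(r)$ exists, and $P(r)/|r|\to\infty$ as $|r|\to\infty$.
\end{enumerate}
\end{proposition}

The existence of the $\Phi^4_3$ theory is classical, see \cite{GJ,Park,BFS,GH}. We include Proposition~\ref{prop:classical} because our proof yields it along the way, in the form we need. The measure $\nu_{\ell,r_\ell(\theta)}$ does not depend on the choice of $m_\delta$: it is the limit of the measures \eqref{eq:lattice} for which $\E|\Phi(x)|^2=I_\delta+\theta$.

\subsection{Main results}

In all three theorems, $V:\R^3\to[0,\infty]$ is measurable, radial and compactly supported, with $\fa>0$. The first theorem concerns the Gibbs state.

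\begin{theorem}\label{thm:state}
Fix $\ell>0$ and $\theta\in\R$. Let $L=\ell\xi$, and choose $\mu$ such that $\tr[\mathcal NG]=\rho L^3$, with $\rho$ and $\xi$ in \eqref{eq:window}. Then, for every $k\ge1$ and all $p_i,q_i\in(2\pi/\ell)\mathbb Z^3$,
\[
\lim_{\beta\to\infty}\Big(\frac\beta{\xi^2}\Big)^k\tr\big[a^*_{p_1/\xi}\cdots a^*_{p_k/\xi}\,a_{q_1/\xi}\cdots a_{q_k/\xi}\,G\big]=\int\prod_{i=1}^k\overline{\hat\Phi(p_i)}\,\hat\Phi(q_i)\de\nu_{\ell,r_\ell(\theta)}(\Phi).
\]
\end{theorem}

In the second theorem, the thermodynamic limit is taken before the dilute limit.

\begin{theorem}\label{thm:pressure}
There is a function $\mu_*=\mu_*(\beta)=16\pi\fa\rc(\beta)(1+o(1))$ such that, as $\beta\to\infty$ and locally uniformly in $r,\theta\in\R$,
\begin{align}
p\big(\beta,\mu_*+r\xi^{-2}\big)&=p(\beta,\mu_*)+\rc(\beta)\,r\xi^{-2}+\frac{P(r)+o(1)}{\beta\xi^3},\label{eq:mainp}\\
f(\beta,\rho)&=\mu_*\rho-p(\beta,\mu_*)+\frac{\sup_{r}\{r\theta-P(r)\}+o(1)}{\beta\xi^3},\label{eq:mainf}
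\end{align}
with $\rho$ in \eqref{eq:window}. If $P$ is differentiable at $r$, both one-sided derivatives of the pressure satisfy
\begin{equation}\label{eq:eos}
\partial_\mu^\pm p\big(\beta,\mu_*+r\xi^{-2}\big)=\rc(\beta)+\frac{8\pi\fa}{\beta^2}\big(P'(r)+o(1)\big).
\end{equation}
\end{theorem}

By Theorem~\ref{thm:state}, the rescaled condensate density
\[
M_\ell(\theta)=\lim_{\beta\to\infty}\beta\xi\,\frac{\tr[a_0^*a_0G]}{L^3}
\]
exists and does not depend on $V$. The ideal gas condenses precisely if $\theta>0$. Our third theorem shows that the interacting gas condenses earlier.

\begin{theorem}\label{thm:shift}
We have $\liminf_{\ell\to\infty}M_\ell(\theta)\ge\theta$ for all $\theta$. There is a universal constant $\theta_0\in(0,1)$ such that
\[
\liminf_{\ell\to\infty}M_\ell(\theta)\ge\theta+\theta_0\qquad\text{for }|\theta|\le1.
\]
In particular, the threshold $\theta_{\mathrm c}=\inf\{\theta:\liminf_\ell M_\ell(\theta)>0\}$ is independent of $V$ and lies in $[-\infty,-\theta_0]$.
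\end{theorem}

\begin{remark}
\begin{enumerate}
\item The results apply to hard spheres. The potential is not rescaled, and no counterterm is added to the Hamiltonian. In Theorem~\ref{thm:state}, the mass renormalization of the field theory results from fixing the particle number.
\item Equation \eqref{eq:eos} is the universal equation of state studied numerically in \cite{PRS}. We do not compute the two constants $\mu_*$ and $p(\beta,\mu_*)$ to the precision of \eqref{eq:mainp}.
\item By \eqref{eq:shift}, Theorem~\ref{thm:shift} gives condensation at temperatures in the window up to $\beta_{\mathrm c}^{-1}(1+c_0\fa\rho^{1/3})$, with a universal $c_0>0$. The coefficient predicted in \cite{Baym} corresponds to $c=-256\pi^3\theta_{\mathrm c}/(3\zeta(3/2)^{4/3})$.
\item Two statements are \emph{not} proved here. First, the limit $\ell\to\infty$ in Theorem~\ref{thm:shift} is taken after the dilute limit, so the theorem does not assert condensation in the thermodynamic limit at fixed $\beta$. Second, we do not show that $\theta_{\mathrm c}>-\infty$. This is now a question about the weakly coupled field theory alone, of the kind treated in \cite{BFS}.
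\item The GP limit of \cite{BDS,CD} with $N$ particles corresponds to $\ell\sim N^{-1/3}$, where only the zero mode is non-Gaussian. In terms of the condensate density $\rho_0$, the condensate energy and the Bogoliubov correction discussed in \cite{CD} are of order $\fa\rho_0^2$ and $\beta^{-1}(\fa\rho_0)^{3/2}$ per volume. For $\rho_0\sim1/(\beta\xi)$ both are of order $1/(\beta\xi^3)$, and the last term in \eqref{eq:mainf} takes their place.
\end{enumerate}
\end{remark}

\subsection{Outline of the article}

In Section~\ref{sec:apriori} we bound the reduced density matrices uniformly in the volume, for positive chemical potentials of order $\fa$. In Section~\ref{sec:field} we measure the quantum field with some noise. The outcome is a classical field, whose law we compute by a polymer expansion. Only the first order in $\fa$ is needed explicitly.

Section~\ref{sec:rg} contains a universality theorem for classical fields. Integrating one scale at a time, with a cumulant expansion for small fields, follows Benfatto et al.\ \cite{Ben}. The mass is tuned by the shooting argument of Bleher and Sinai \cite{BS}. Instead of expanding around large fields, we show that they do not occur. For this we use a static version of the maximum principle, which is familiar from stochastic quantization \cite{MW}.

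In Section~\ref{sec:proof} we apply the universality theorem to the Bose gas and to the lattice model, and prove Proposition~\ref{prop:classical} and Theorems~\ref{thm:state} and \ref{thm:pressure}. Theorem~\ref{thm:shift} is proved in Section~\ref{sec:shift}, by showing that the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS} is not saturated. The appendices treat the two-body problem and finite-size corrections.

\section{A priori bounds}\label{sec:apriori}

From now on we measure lengths in units of $\beta^{1/2}$. Then $\beta=1$, $\fa\to0$, $\xi=1/(8\pi\fa)$, and $V$ is supported in $\{|x|\le R\fa\}$ with $R$ fixed. The critical density is a constant with $16\pi\rc<3$. We write $z=e^\mu$ and always assume that $\fa$ is small enough.

\subsection{Collisions of Brownian paths}

Let $p_t$ be the kernel of $e^{t\Delta}$, and let $\W^t_{x,y}$ be the Brownian bridge measure of total mass $p_t(x-y)$. Paths on the torus are lifted to $\R^3$ when convenient. Two paths \emph{collide} if their distance is at most $R\fa$ at some time. Let $n_s(\omega)$ be the least number of consecutive time intervals into which a path $\omega$ can be cut such that each piece has diameter at most $s$. We put
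\[
\sv(\omega)=n_1(\omega)+\fa^2n_\fa(\omega).
\]
This quantity is subadditive under concatenation, and $\sv(\omega)\ge\max\{1,\operatorname{diam}\omega\}$.

\begin{lemma}\label{lem:paths}
For all paths $\omega,\omega'$, all $M>0$ and $1/3\le t\le1$,
\begin{align}
\big|\{x:\omega\text{ and }\omega'+x\text{ collide}\}\big|&\lesssim\fa\,\sv(\omega)\sv(\omega'),\label{eq:excl}\\
\int e^{M\sv}\de\W^t_{x,y}&\lesssim_Me^{-|x-y|}.\label{eq:bridge}
\end{align}
\end{lemma}
\begin{proof}
The path $\omega-\omega'$ consists of at most $n_\fa(\omega)+n_\fa(\omega')$ pieces of diameter at most $2\fa$. This gives \eqref{eq:excl}. Let $\tau$ be the exit time of Brownian motion from a ball of radius $1/2$ around its starting point. Then $\mathbb P(n_1>j)\le e^\lambda(\E e^{-\lambda\tau})^j$ for all $\lambda>0$, so $n_1$ has all exponential moments. By subadditivity, Brownian scaling and Jensen's inequality, the same holds for $\fa^2n_\fa$, uniformly in $\fa$. The Cauchy--Schwarz inequality reduces \eqref{eq:bridge} to one half of the bridge, whose measure is dominated by a multiple of the law of Brownian motion. The decay comes from $\sv\ge|x-y|$.
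\end{proof}

The scattering length enters through the next lemma, which is proved in Appendix~\ref{app:two}. Let $K_t$ be the kernel of $e^{2t\Delta}-e^{t(2\Delta-V)}$ on $\R^3$, and let
\[
K_t^0(x,y)=8\pi\fa\int_0^tp_{2s}(x)\,p_{2(t-s)}(y)\de s.
\]

\begin{lemma}\label{lem:two}
There is $c>0$ such that, for $1/3\le t\le1$,
\begin{align}
0\le K_t(x,y)&\lesssim\fa\,(|x|^{-1}+|y|^{-1})\,e^{-c(x^2+y^2)},\label{eq:K1}\\
|K_t(x,y)-K_t^0(x,y)|&\lesssim\fa^{21/20}(|x|^{-2}+|y|^{-2})\,e^{-c(x^2+y^2)}.\label{eq:K2}
\end{align}
\end{lemma}

\subsection{The reduced density matrices}

Let $\gamma^{(k)}(X;Y)=\tr[a^*_{y_1}\cdots a^*_{y_k}a_{x_1}\cdots a_{x_k}G]$, with $a_x$ the annihilation operator at the point $x$. For $\mu>0$ the ideal gas does not exist, so a bound has to come from the repulsion.

\begin{proposition}\label{prop:ruelle}
Let $\mu\le4\fa$ and $L\ge\fa^{-1/2}$. Then $Z_L(\mu)<\infty$, and $0\le\gamma^{(k)}\le(Ck)^k$ for $1\le k\le\fa^{-1/2}$.
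\end{proposition}
\begin{proof}
We restrict the state to $\mathcal N\le N_{\max}$ and prove bounds that are uniform in $N_{\max}$. Integrating the bound on the density over $[-1,\mu]$ then shows $Z_L(\mu)<\infty$, and the restriction can be removed. The Feynman--Kac formula \cite{Gin} gives
\begin{equation}\label{eq:gin}
\gamma^{(k)}(X;Y)=\sum_{\pi\in S_k}\ \sum_{n_1,\dots,n_k\ge1}z^{n_1+\dots+n_k}\int\mathsf r(\omega)\prod_i\de\W^{n_i}_{x_i,y_{\pi(i)}}(\omega_i).
\end{equation}
Here $\omega$ is viewed as a collection of \emph{legs}, that is, pieces of duration one. Its energy $U(\omega)$ is the sum of $\int_0^1V$ over all pairs of legs. The weight $\mathsf r(\omega)$ is the integral of $e^{-U(\omega\cup\omega'')}/Z_L$ over configurations $\omega''$ of closed loops. Since $V\ge0$,
\begin{equation}\label{eq:mono}
0\le\mathsf r(\omega\cup\omega')\le e^{-U(\omega)}\,\mathsf r(\omega').
\end{equation}
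Let $t=\lceil1/\fa\rceil$, so that $z^{2t}\lesssim1$. Let $f_x=p_t(\cdot-x)$, periodized, and $k_0=\lceil A\sqrt t\,\rceil$ with a constant $A\ge1$.

\emph{Step 1: many paths are unlikely to survive together.} Let $s_j$ be the expectation of $e^{-U}$ for $j$ independent Brownian motions of duration $t$ with initial density $f_0$. We claim that, given $M$, one can choose $A$ such that
\begin{equation}\label{eq:surv}
s_j\le e^{-Mk_0}\qquad\text{for }k_0/2\le j\le k_0.
\end{equation}
We may work in $\R^3$, since this lowers $U$. Call a leg good if it starts in $\{|x|\le M'\sqrt t\}$ and its endpoints are at most $M'$ apart. By Markov's inequality, a given path has fewer than $t/2$ good legs with a probability $\pi_0$ that tends to zero as $M'\to\infty$, uniformly in $t$. We fix $M'$ such that $2^{k_0}\pi_0^{k_0/4}\le e^{-Mk_0}/2$. Outside an event of at most this probability there are at least $k_0t/8$ good legs. They start in at most $C't^{3/2}$ unit cubes, where primed constants depend on $M'$. With $d=\lfloor A/(16C')\rfloor$, we can therefore form at least $k_0t/(16d)$ disjoint groups, each consisting of $d$ good legs that start in a common cube.

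We condition on all positions at integer times. The legs become independent bridges, and we keep only the interaction within each group during the time interval $[1/3,2/3]$. The law of the middle third of a good leg has a density with respect to $\de x\de y\de\W^{1/3}_{x,y}$. This density is bounded above, and it is bounded below when $x,y$ lie in the cube. For a pair $e$ in a group, let $\mathsf f_e=1-e^{-\int V}$. Lemma~\ref{lem:two} gives $\E\mathsf f_e\ge c'\fa$, and Lemma~\ref{lem:paths} gives $\E\mathsf f_e\mathsf f_{\tilde e}\le C'\fa^2$ for $e\ne\tilde e$. By Bonferroni's inequality, a group contributes a factor of at most $1-c'\fa d^2+C'\fa^2d^4$. For small $\fa$ the product over all groups is at most $e^{-c'dk_0/32}$. Taking $A$ large proves \eqref{eq:surv}.

\emph{Step 2: smeared fields.} Define $u$ by $u^{k_0}=\tr[a(f_0)^{k_0}a^*(f_0)^{k_0}G]$. Anti-normally ordered expectations are moments of a probability measure, the Husimi measure. For nonnegative test functions they dominate the normally ordered ones. H\"older's inequality and translation invariance thus give
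\begin{equation}\label{eq:holder}
\gamma^{(j)}(f_{x_1},\dots,f_{x_j};f_{y_1},\dots,f_{y_j})\le u^j\qquad\text{for }j\le k_0.
\end{equation}
By the commutation relations, $u^{k_0}$ is given by \eqref{eq:gin}, tested with $f_0$, where now $n_i=0$ is allowed. Call a path short if $n_i\le2t$, and let $j$ be the number of long paths. Using \eqref{eq:mono}, we drop all interactions of the short paths. Each of them then contributes at most $\sum_{n\le2t}z^n\langle f_0,e^{n\Delta}f_0\rangle\lesssim t^{-1/2}$. We also drop the interactions of the first $2t$ legs of the long paths, except for those among their first $t$ legs. The next $t$ legs produce test functions $f_{x_i}$, so \eqref{eq:holder} applies to what remains. Hence
\[
u^{k_0}\le\sum_{j=0}^{k_0}\binom{k_0}j^2(k_0-j)!\,(Ct^{-1/2})^{k_0-j}C^js_ju^j\le(C_1u)^{k_0}\max_j\Big(\frac{k_0}{u\sqrt t}\Big)^{k_0-j}s_j,
\]
with $C_1\ge1$ independent of $A$. We choose $e^M>C_1$ in \eqref{eq:surv} and use $s_j\le1$ for $j<k_0/2$. The last inequality is then impossible if $u>C_1^2k_0/\sqrt t$. Therefore $u\lesssim1$.

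\emph{Step 3: pointwise bounds.} We split \eqref{eq:gin} in the same way. A short path now contributes at most $C\sum_{1\le n\le2t}(n^{-3/2}+L^{-3})\lesssim1$. For a long path we drop the interactions of its first and last $t$ legs, and use \eqref{eq:holder}. This gives $\gamma^{(k)}\le\sum_j\binom kj^2(k-j)!\,C^k\le(Ck)^k$.
\end{proof}

\section{The effective classical field}\label{sec:field}

\subsection{Parameters and local polynomials}

We fix $\eps=10^{-3}$ and $D=3000$. We also fix a radial, nonincreasing function $\chi$ with smooth square root, equal to $1$ for $|p|\le1$ and to $0$ for $|p|\ge2$. A constant $B\ge4$ is chosen in Section~\ref{sec:map}. For a small constant $\eta\in(0,\eps)$, let $b\in[\xi^{2\eta},B\xi^{2\eta})$ be such that $b/\xi$ is an integer power of $B$. In finitely many places we lose a factor $b^C$, with $C$ depending only on $D$. We take $\eta$ so small that these factors are at most $\xi^{-\eps/2}$.

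A \emph{local polynomial} is a finite sum
\[
w(\phi)=\sum_{j\ge0}\int\prod_{i=1}^j\overline{\phi(x_i)}\phi(y_i)\de w_j(X),\qquad\|w_j\|=\int\langle X\rangle^{10}\de|w_j|(X)<\infty,
\]
where $w_j$ is a complex measure in the variable $X=(x_1,\dots,y_j)\in\R^{6j}$. We require $w$ to be real and invariant under $\phi\mapsto\phi(-\,\cdot)$. We write $|w|_h=\sum_jh^{2j}\|w_j\|$ and, for periodic $\phi$,
\[
\int_\Lambda w=\int_\Lambda w(\phi(x+\cdot))\de x.
\]
The local polynomial $|\phi(0)|^{2j}$ is denoted by $|\phi|^{2j}$.

If $\hat\phi$ is supported in $\{|p|\le M\}$ with $M\ge1$, Bernstein's inequality states that $\|\phi\|_\infty^k\lesssim_kM^3\int_\Lambda|\phi|^k$. Suppose that $L$ and $M$ are bounded by powers of $1/g$. For a random field and every $c>0$ we then have
\begin{equation}\label{eq:bern}
\sup_x\|\phi(x)\|_{L^k}\lesssim_kA\ \text{ for all }k\quad\Longrightarrow\quad\|\phi\|_\infty\le g^{-c}A\ \text{ w.o.p.}
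\end{equation}

\subsection{A weak measurement of the field}

Let $\chi_b(p)=\chi(p/b)$ and $q=1-\chi_b$. For a field $J$ we define the nonnegative quadratic form
\[
\mathcal M(J)=e^{a^*(J)}\Big(\bigoplus_nq^{\otimes n}\Big)e^{a(J)}.
\]
Its matrix element between the vectors $e^{a^*(\psi)}\Omega$ and $e^{a^*(\psi')}\Omega$, with $\Omega$ the vacuum, is
\begin{equation}\label{eq:symbol}
\exp\big(\langle\psi,J\rangle+\langle J,\psi'\rangle+\langle\psi,q\psi'\rangle\big).
\end{equation}
A Gaussian integration shows that $\int\mathcal M(J)\de\G_{\chi_b}(J)=1$. Hence
\begin{equation}\label{eq:law}
\tr[G\mathcal M(J)]\de\G_{\chi_b}(J)
\end{equation}
is a probability measure. The same computation shows that the moments of $J$ are the normally ordered moments of $\chi_ba+\zeta$, where $\zeta$ is an independent field with law $\G_{\chi_b}$. In particular, the moments of $\hat J(p)$ with $|p|\le b$ are the anti-normally ordered moments of $a_p$. Proposition~\ref{prop:ruelle} and \eqref{eq:bern} give
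\begin{equation}\label{eq:Jbound}
\|J(x)\|_{L^k}\lesssim_kb^{3/2},\qquad\|J\|_\infty\le b^2\ \text{ w.o.p.}
\end{equation}
Here and in the rest of this section we assume $|\mu|\le4\fa$ and $\fa^{-1/2}\le L\le\fa^{-50}$.

We divide $\Lambda$ into equal cubes $Q$ of side length between $1$ and $2$. Let $\Pi$ be the projection onto the configurations with at most $n_*=\lceil\fa^{-3\eps}\rceil$ particles in each cube. Proposition~\ref{prop:ruelle} gives $\tr[(1-\Pi)G]=O(\fa^\infty)$. Therefore
\[
Z_\Pi(J)=\tr\big[z^{\mathcal N}e^{-\mathcal H/2}\,\Pi\,e^{-\mathcal H/2}\mathcal M(J)\big]
\]
defines a nonnegative measure $Z_L^{-1}Z_\Pi\de\G_{\chi_b}$ that is dominated by \eqref{eq:law} and has mass $1-O(\fa^\infty)$. With $J_s=e^{s\Delta}J$, we define the local polynomials
\[
\mathsf t(J)=|J_{1/2}(0)|^2,\qquad\mathsf u(J)=4\pi\fa\int_0^1\overline{J_{1-s}(0)}^{\,2}J_s(0)^2\de s.
\]

\begin{proposition}\label{prop:action}
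There is a local polynomial $y$ of degree at most $2D$, independent of $L$ and polynomial in $z$, such that
\[
\log Z_\Pi(J)=\int_\Lambda(z\mathsf t-z^2\mathsf u-y)+O(\fa^2)\qquad\text{whenever }\|J\|_\infty\le\fa^{-\eps}.
\]
Moreover, $\|y_j\|+\|\partial_\mu y_j\|$ is $O(\fa^{21/20})$ for $j\le2$ and $O(\fa^{1+(j-2)/6})$ for $j\ge3$.
\end{proposition}

\subsection{The polymer expansion}

Let $\de\W=\de x\de y\de\W^1_{x,y}$. We expand \eqref{eq:symbol} and apply the Feynman--Kac formula to find
\begin{multline}\label{eq:FK}
Z_\Pi(J)=\sum_n\frac{z^n}{n!}\sum_\sigma\int\prod_{i=1}^n\de\W(\omega_i)\,\Pi(x_1,\dots,x_n)\,e^{-U(\omega)}\\
\times\prod_{i\in\operatorname{dom}\sigma}\check q\big(\omega_i(1)-\omega_{\sigma(i)}(0)\big)\prod_{i\notin\operatorname{dom}\sigma}J(\omega_i(1))\prod_{j\notin\operatorname{ran}\sigma}\overline{J(\omega_j(0))}.
\end{multline}
Here $x_i=\omega_i(1/2)$, and $\sigma$ runs over the injective maps from subsets of $\{1,\dots,n\}$ to $\{1,\dots,n\}$. We call the pairs $(i,\sigma(i))$ \emph{links}. The kernel $\check q$, which is periodized in \eqref{eq:FK}, is a signed measure whose absolute moments are bounded uniformly in $b$.

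We write $e^{-U}=\prod_{i<j}(1-\mathsf f_{ij})$ with $\mathsf f_{ij}=1-\exp(-\int_0^1V(\omega_i-\omega_j))$, and expand the product as a sum over graphs. Collecting the graphs whose set of non-isolated vertices is $S$, we get
\[
e^{-U}=\sum_S\mathsf D_S,\qquad\mathsf D_S=\sum_{S'\subset S}(-1)^{|S\setminus S'|}e^{-U(\omega_{S'})}.
\]
Thus $|\mathsf D_S|\le2^{|S|}$, and $\mathsf D_S=0$ unless every path in $S$ collides with another path in $S$. Also, $\mathsf D_S$ factorizes over groups of paths that do not collide with each other.

The particles outside $S$ are called \emph{free}. We integrate the two halves of their paths at fixed midpoint. A link with a free particle at one or both ends then carries the kernel of $qe^{\Delta/2}$ or $qe^\Delta$. Since $q(p)=0$ for $|p|\le b$,
\begin{equation}\label{eq:small}
\text{these kernels are }O(\fa^\infty)\langle x\rangle^{-k}\text{ for every }k.
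\end{equation}
A particle is \emph{active} if it belongs to $S$ or to a link. Let $e_k(\lambda)=\sum_{0\le i\le k}\lambda^i/i!$ and $\lambda_Q=z\int_Q|J_{1/2}|^2\lesssim\fa^{-2\eps}$. Summing over the inactive particles gives $\prod_Qe_{n_*-j_Q}(\lambda_Q)$, where $j_Q$ counts the active particles with midpoint in $Q$. Hence
\begin{equation}\label{eq:Xi}
Z_\Pi(J)=\Xi(1)\prod_Qe_{n_*}(\lambda_Q)=\Xi(1)\exp\Big(z\int_\Lambda\mathsf t+O(\fa^\infty)\Big).
\end{equation}
Here $\Xi(u)$ is the sum \eqref{eq:FK} restricted to active particles, with $z$ replaced by $uz$, and with $\Pi$ replaced by
\begin{equation}\label{eq:ratio}
\prod_Q\frac{e_{n_*-j_Q}(\lambda_Q)}{e_{n_*}(\lambda_Q)}\in[0,\Pi].
\end{equation}

\begin{lemma}\label{lem:polymer}
For $|u|\le\fa^{-1/16}$, the polynomial $\Xi(u)$ has an analytic logarithm, and $|\log\Xi(u)|\lesssim L^3$.
\end{lemma}
\begin{proof}
The support of a particle in $S$ is the set of cubes within distance $1$ of its path. The support of a free particle is the cube containing its midpoint. Two particles are adjacent if they are linked or if their supports intersect. The weights factorize over connected components. Thus $\Xi(u)$ is the sum of $\prod_iK(\gamma_i)$ over all families of disjoint nonempty sets $\gamma_i$ of cubes, where $K(\gamma)$ is the sum over connected configurations with total support $\gamma$. By the theorem of Koteck\'y and Preiss \cite{KP}, the lemma follows if
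\begin{equation}\label{eq:KP}
\sum_{\gamma\ni Q}|K(\gamma)|\,e^{|\gamma|}\le1\qquad\text{for every }Q.
\end{equation}
Let $T(\gamma)$ be the minimum, over all trees on $\gamma$, of the product of $\langle\text{length}\rangle^4$ over the edges. By Cayley's formula there is a constant $M$ with $\sum_{\gamma\ni Q}e^{-M|\gamma|}/T(\gamma)\le1$. It therefore suffices to show
\begin{equation}\label{eq:goal}
e^{(M+2)|\gamma|}\,T(\gamma)\,|K(\gamma)|\le e^{|\gamma|}.
\end{equation}
A connected configuration of $n$ particles with support $\gamma$ satisfies
\[
e^{(M+2)|\gamma|}T(\gamma)\le C^n\prod_{i\in S}e^{C\sv(\omega_i)}\prod_{i\in\operatorname{dom}\sigma}\langle x_i-x_{\sigma(i)}\rangle^4.
\]
After inserting this bound we forget about connectedness, and only retain that all midpoints lie in $\gamma$.

In one half of the time interval, at least $|S|/2$ paths take part in a collision. By symmetry, and at the price of a factor $2$, we assume that it is the second half. Two-colouring a spanning forest of these collisions yields a set $S_0\subset S$ with $|S_0|\ge|S|/4$, each of whose paths collides in the second half with a path in $S\setminus S_0$. We sum over $S_0$, keep only these collision constraints, and insert the factor $\fa^{|S|/8-|S_0|/2}\ge1$.

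We fix the midpoints and the second halves $\omega_i^+$, $i\in S$, and integrate over the first halves using \eqref{eq:bridge}. Each link then leaves a factor $C\langle x_i-x_{\sigma(i)}\rangle^{-4}$, times a power of $\sv(\omega_i^+)$ if $i\in S$. By \eqref{eq:small}, we also gain a factor $\fa$ for each free particle. Because of $\Pi$, the sum over $\sigma$ is at most
\[
\prod_j\Big(1+\sum_i\langle x_i-x_j\rangle^{-4}\Big)\le(Cn_*)^n.
\]
Including the factors of $J$, each particle costs at most $\Theta=C|u|n_*\fa^{-2\eps}\le\fa^{-1/10}$.

We now drop $\Pi$ and sum over the three kinds of particles separately. The free particles give $\exp(C\Theta\fa|\gamma|)$. By \eqref{eq:excl}, the particles in $S_0$ give $\prod_{i\in S\setminus S_0}\exp(C\Theta\fa^{5/8}\sv(\omega_i^+))$. By \eqref{eq:bridge}, the particles in $S\setminus S_0$ then give $\exp(C\Theta\fa^{1/8}|\gamma|)$. The left side of \eqref{eq:goal} is thus at most $2e^{o(1)|\gamma|}\le e^{|\gamma|}$.
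\end{proof}

\subsection{Proof of Proposition~\ref{prop:action}}

By Lemma~\ref{lem:polymer} and Cauchy's estimate, $\log\Xi(1)$ is the sum of the first $D$ Taylor coefficients of $\log\Xi$, up to an error $O(L^3\fa^{D/16})=O(\fa^2)$. For at most $D$ particles, \eqref{eq:ratio} equals $1+O(\fa^\infty)$, and all absolute integrals are bounded by powers of $1/\fa$. We may therefore replace \eqref{eq:ratio} by $1$ in these coefficients. By the exponential formula, the $n$-th coefficient then becomes the sum of those terms in \eqref{eq:FK}, without $\Pi$, in which $n$ active particles are connected by links and by edges $-\mathsf f_{ij}$.

On $\R^3$, with $x_1=0$, this sum defines a polynomial in $J$ of degree at most $2n$. We take its real part. Its integral over $\Lambda$ differs from the sum on the torus only through configurations containing a path or a link of diameter at least $L/(10D)$. These contribute $O(\fa^\infty)$. It remains to bound the kernels.

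We choose a spanning forest of the edges and bound the other $\mathsf f_{ij}$ by $1$. The indicator of a collision of $\omega_i$ and $\omega_j$ is at most $C_k(\sv(\omega_i)\sv(\omega_j))^k\langle x_i-x_j\rangle^{-k}$ for every $k$. After integrating over the first halves as above, the links decay in the same way. So all weighted norms are bounded. By \eqref{eq:small}, the terms with a free particle are $O(\fa^\infty)$. Consider now the terms without free particles.

\emph{The case $n=2$.} After separating the center of mass, the edge carries the kernel $K_1$. By \eqref{eq:K2}, replacing it by $K_1^0$ costs $O(\fa^{21/20})$. This is also true in the presence of links. Indeed, $\check q$ is a superposition of shifted point masses, and the right side of \eqref{eq:K2} is integrable over $\{y=\pm x+\text{const}\}$, uniformly in the constant. With $K_1^0$, the term without links gives $-z^2\int_\Lambda\mathsf u$. In the other terms, each link produces the kernel of $qe^\Delta$ at the origin, which is $O(\fa^\infty)$.

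\emph{The case $n\ge3$.} We claim the bound $O(\fa^{\max\{2,n/4\}})$. The forest has at least $\max\{2,n/2\}$ edges, and each forces a collision in one of the two halves of the time interval. Suppose that one half, say the second, contains $l\ge\max\{2,n/4\}$ of these collisions. We integrate over the first halves, extend the $l$ edges to a spanning tree of edges and links, and integrate the midpoints along this tree. By \eqref{eq:excl}, each of the $l$ edges gives a factor $\fa$.

The only remaining possibility is a forest with two edges, one in each half. We apply \eqref{eq:K1} to both, with $t=1/2$ and with the hard core of radius $R\fa$. The product of the two singular factors is at most
\[
C\fa^2\sum_{i\ne j}\ \sum_{s\in\{0,1/2,1\}}|\omega_i(s)-\omega_j(s)|^{-2}.
\]
It is multiplied by Gaussians in the displacements of all half paths and in $x_i-x_j$ along the two edges. Once the shifts in the links are fixed, $\omega_i(s)$ and $\omega_j(s)$ are distinct integration variables. The singularity is thus integrable, and the term is $O(\fa^2)$.

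Since $\max\{2,n/4\}\ge1+(j-2)/6$ for $j\le n$, the proposition follows from \eqref{eq:Xi}. \qed

\section{Renormalization of the classical field}\label{sec:rg}

Throughout this section $g>0$ is small, and
\begin{equation}\label{eq:range}
h=g^{-\eps},\qquad g^{-1/2}\le L\le g^{-50}.
\end{equation}
Let $\tau_h:\mathbb C\to\{|u|\le2h\}$ be a smooth map with derivative bounded uniformly in $h$, equal to the identity for $|u|\le h$. We will use the following consequence of Gaussian integration by parts. Under a probability measure proportional to $e^{-F}\de\G_\Gamma$, a linear functional $Y=\langle f,\phi\rangle$ satisfies, for even $k$,
\begin{equation}\label{eq:ibp}
\|Y\|_{L^k}\lesssim_k\langle f,\Gamma f\rangle^{1/2}+\|\Gamma f\|_1\sup_x\|\bar\partial_xF\|_{L^k}.
\end{equation}
To see this, integrate one factor $Y$ in $\E|Y|^k$ by parts and apply H\"older's inequality. If $\Gamma(0)=\infty$, we require $\hat f(0)=0$.

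\subsection{Integration of one scale}

Let $\Gamma\ge0$ be an even multiplier supported in $\{|p|\le M\}$, with $|\check\Gamma(x)|\le M\langle x\rangle^{-14}$ and $1\le M\le h$. Let $\zeta$ be the Gaussian field on $\R^3$ with covariance $\Gamma$. For a local polynomial $w$ of degree at most $2D$, we put $w^x=w((\phi+\zeta)(x+\cdot))$ and
\[
(\mathcal R_\Gamma w)(\phi)=\sum_{k=1}^D\frac{(-1)^{k-1}}{k!}\int\operatorname{Cum}(w^0,w^{x_2},\dots,w^{x_k})\de x_2\cdots\de x_k,
\]
where $\operatorname{Cum}$ is the joint cumulant with respect to $\zeta$. By Wick's theorem, it is a sum over connected graphs. We integrate the lines of a spanning tree and bound the other lines by $M$. This shows that the $k$-th term is a $k$-linear map of local polynomials with norm $O(M^C)$.

\begin{lemma}\label{lem:gauss}
If $|w|_h\le g^{1/2}$ and $\|\phi\|_\infty\le h/2$, then
\[
-\log\int\mathbf 1\{\|\phi+\zeta\|_\infty\le h\}\,e^{-\int_\Lambda w(\phi+\zeta)}\de\G_\Gamma(\zeta)=\int_\Lambda\mathcal R_\Gamma w+O(g^2).
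\]
The same holds for fields on the unit lattice in $\Lambda$, with sums in place of integrals.
\end{lemma}
\begin{proof}
Let $F=\int_\Lambda w(\phi+\zeta)$, and let $\tilde F$ be the same expression with the field $\tau_h(\phi+\zeta)$. Then $|\bar\partial_x\tilde F|\lesssim g^{1/2}$. Let $\E_s$ be the expectation for the probability measure proportional to $e^{-s\tilde F}\de\G_\Gamma$, $0\le s\le1$. By \eqref{eq:ibp}, $\|\zeta(x)\|_{L^k}\lesssim_kh^{1/2}$, and so $\|\zeta\|_\infty<h/2$ w.o.p. We may thus drop the constraint if we replace $F$ by $\tilde F$. The left side of the claim equals
\[
\int_0^1\E_s\tilde F\de s+O(g^\infty)=\int_0^1\E_sF\de s+O(g^\infty).
\]

For a polynomial $Y$ in $\zeta$, let $Y^\flat$ be obtained by deleting its mean under $\E_0$ and dividing its Wick component of degree $j$ by $j$. Define
\[
\mathcal TY=\sum_p\Gamma(p)\big(\partial_pY^\flat\,\bar\partial_pF+\bar\partial_pY^\flat\,\partial_pF\big).
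\]
Integration by parts gives $\E_sY=\E_0Y-s\,\E_s\mathcal TY+O(g^\infty)$, where the error comes from replacing $\tilde F$ by $F$. We view $\mathcal T^kF$ as the integral over $\Lambda$ of a polynomial in the two fields $\phi,\zeta$, and measure its kernels in total variation, with a weight $h$ for each field. A contraction replaces two fields by a factor $O(M)\le h^2$. Each application of $\mathcal T$ therefore costs a factor $CM|w|_h\le g^{1/3}$. After $D$ iterations,
\[
\int_0^1\E_sF\de s=\sum_{k=1}^D\frac{(-1)^{k-1}}k\,\E_0\mathcal T^{k-1}F+O(L^3g^{D/3}).
\]
The identity $\E_0[YF^j]=\E_0Y\,\E_0F^j+j\,\E_0[(\mathcal TY)F^{j-1}]$ shows that $(k-1)!\,\E_0\mathcal T^{k-1}F$ is the $k$-th cumulant of $F$, as in \cite{NP}.

It remains to pass from the torus to $\R^3$. We unfold the lines of a spanning tree. On each other line, the periodized covariance differs from $\check\Gamma(x)$ by $O(M\langle x\rangle^{10}L^{-10})$. The total error is $O(L^{-7})=O(g^2)$. The proof on the lattice is the same.
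\end{proof}

\subsection{The renormalization map}\label{sec:map}

Let $\mathcal W$ be the Banach space of local polynomials of degree at most $2D$ without constant term. We identify two of them if they agree on all bounded fields with Fourier support in $\{|p|\le2\}$, and use the quotient norms for the $w_j$. Contractions with covariances supported in this ball respect the identification, since they are superpositions of derivatives along such fields. Each $w\in\mathcal W$ can be written uniquely as
\[
w=-m|\phi|^2+\tfrac12\lambda|\phi|^4+v,
\]
where $v_1$ and $v_2$ vanish on constant fields. We set $\|v\|=\sum_j\|v_j\|$ and $\|w\|=|m|+|\lambda|+\|v\|$.

For $s\ge1$, let $(S_sw)(\phi)=s^3w(s^{-1/2}\phi(\cdot/s))$. This multiplies $m$ by $s^2$ and $\lambda$ by $s$, and
\begin{equation}\label{eq:irr}
\|S_sv\|\le C_0\|v\|\qquad\text{uniformly in }s\ge1.
\end{equation}
Indeed, $S_s$ multiplies the $j$-th kernel by $s^{3-j}$ and replaces $X$ by $X/s$, which settles $j\ge3$. For $j\le2$, write $\phi=\check\chi_2*\phi$ with $\chi_2=\chi(\cdot/2)$, and expand in $X/s$ around zero. The term of order zero vanishes by the definition of $v$, and the term of order one by reflection symmetry. The remainder has norm $O(s^{-2}\langle X\rangle^{10})$. This proves \eqref{eq:irr}. We fix $B\ge\max\{4,C_0\}$.

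For a \emph{mesh} $\delta\in[0,1]$, let
\[
\cC(p)=\frac{\chi(p)}{E_\delta(p)},\qquad\cC'(p)=\frac{\chi(Bp)}{E_\delta(p)},\qquad\Gamma=\cC-\cC'.
\]
The multiplier $\Gamma$ is smooth and vanishes for $|p|\le1/B$. The kernel $\check\cC$ on $\R^3$ is bounded, and $\wick w$ denotes Wick ordering with respect to it. A subscript indicates Wick ordering for another covariance. We write
\begin{equation}\label{eq:map}
\mathcal R_\Gamma(\wick w)=e(w)+\wick{\tilde w}_{\cC'},
\end{equation}
where $e(w)$ is a number and $\tilde w$ has no constant term. We delete from $\tilde w$ the terms of degree larger than $2D$ and define
\[
w'=S_B\tilde w=S_Bw+Q(w).
\]
The rescaling $\phi(x)=B^{1/2}\phi'(Bx)$ turns $\G_{\cC'}$ into $\G_\cC$ on the torus of side $L/B$, with mesh $\delta/B$.

The maps $Q$ and $e$ are continuous polynomials on $\mathcal W$ that vanish to second order at $0$. Their coefficients are Lipschitz in $\delta$. Moreover,
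\begin{equation}\label{eq:orth}
\text{the quadratic part of $e$ does not couple components of different degree.}
\end{equation}
To see this, note that $e$ is the expectation of \eqref{eq:map} for the Gaussian field on $\R^3$ with covariance $\cC'$. Now use $\E_{\cC'}\operatorname{Cov}_\Gamma(Y,Y')=\operatorname{Cov}_\cC(Y,Y')-\operatorname{Cov}_{\cC'}(\E_\Gamma Y,\E_\Gamma Y')$ and the orthogonality of Wick polynomials.

We call $w$ \emph{$g$-admissible} if
\begin{equation}\label{eq:adm}
|m|\le g,\qquad|\lambda-g|+\|v\|\le2g^{1+\eta},\qquad\|v_j\|\le g^{1+(j-2)/10}\quad(j\ge3).
\end{equation}
A term of degree $2j$ in the $k$-th cumulant comes from components with $j_1+\dots+j_k\ge j$. For admissible $w$ its norm is therefore
\begin{equation}\label{eq:degree}
O(g^{k+(j-2k)/10})=O(g^{1+(j-2)/10}g^{4(k-1)/5}).
\end{equation}
Hence $w'$ satisfies the last condition in \eqref{eq:adm} with $Bg$ in place of $g$. For $\|\phi\|_\infty\le h$, the deleted terms contribute $O(L^3g^{(1/10-2\eps)D})=O(g^2)$ to the integral over $\Lambda$.

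\subsection{Absence of large fields}

For use in Section~\ref{sec:shift}, we allow for a \emph{source} $A=\sum_p\alpha(p)|\hat\phi(p)|^2$, where $\alpha$ is real and even, with $\int\langle gx\rangle^{10}|\check\alpha(x)|\de x\le g^2$. Until then, $A=0$ suffices. Let
\[
\cZ_L(w,A)=\int\mathbf 1\{\|\phi\|_\infty\le h\}\exp\Big(-\int_\Lambda\wick w+A\Big)\de\G_\cC,
\]
and let $\nu_L(w,A)$ be the associated probability measure. The next lemma shows that the constraint is never felt.

\begin{lemma}\label{lem:large}
If $w$ is $g$-admissible and $A$ is a source, then $\|\phi\|_\infty\le g^{\eta/5}h$ w.o.p.\ under $\nu_L(w,A)$.
\end{lemma}
\begin{proof}
Write $\int_\Lambda\wick w-A=\int_\Lambda(\frac g2|\phi|^4+\mathsf R)$. By \eqref{eq:adm}, $|\mathsf R|_h\lesssim g^{1+\eta}h^4$ if the spatial weight is omitted. Let $\mathsf U(u)=\frac g2|u|^4$ for $|u|\le h$, and $\mathsf U(u)=gh^2|u|^2-\frac g2h^4$ otherwise. We define
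\begin{equation}\label{eq:mod}
\hat W=\int_\Lambda\big(\mathsf U(\phi)+\mathsf R(\tau_h\phi)\big).
\end{equation}
The measure $\nu_L(w,A)$ is obtained by conditioning the probability measure $\hat\nu\propto e^{-\hat W}\de\G_\cC$ on $\|\phi\|_\infty\le h$. It suffices to prove the claim for $\hat\nu$, which is translation invariant and has all moments. We have
\[
\bar\partial_x\hat W=F(\phi(x))+O(g^{1+\eta}h^3),\qquad F(u)=g\min\{|u|,h\}^2u,
\]
and $F$ has Lipschitz constant $3gh^2$. Fix an even $k\ge4$ and let $X=\|\phi(0)\|_{L^k}$. Constants may depend on $k$. Let $\mathsf P_s$ be the multiplier $\chi(sp)$.

We first show that $\phi$ is nearly constant over long distances. A dyadic decomposition shows that the kernel of $(1-\mathsf P_s)\cC$ has $L^1$ norm $O(s^2)$. For $s=g^{-2/5}$, \eqref{eq:ibp} gives
\[
\|(1-\mathsf P_s)\phi(0)\|_{L^k}\lesssim1+s^2gh^2(X+h)\lesssim1+g^{1/6}X.
\]
Since $\|\nabla\mathsf P_s\phi(0)\|_{L^k}\lesssim X/s$, we obtain $\|\phi(x)-\phi(0)\|_{L^k}\lesssim1+(g^{1/6}+g^{2/5}|x|)X$.

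Now let $\mathsf P=\mathsf P_{g^{-1/3}}$, $\psi=\mathsf P\phi$ and $Y=\|\psi(0)\|_{L^k}$. We integrate the last bound against the kernel of $\mathsf P$. This gives $\|\psi(0)-\phi(0)\|_{L^k}\lesssim1+g^{1/15}X$, hence $X\lesssim1+Y$, and
\begin{equation}\label{eq:force}
\|(\mathsf P\bar\partial\hat W)(0)-F(\psi(0))\|_{L^k}\lesssim gh^2\big(g^\eta h+g^{1/15}Y\big).
\end{equation}
On the support of $\mathsf P$ we have $\cC^{-1}=E_\delta$. With $H=|\psi(0)|^{k-2}\overline{\psi(0)}$, integration by parts in these modes, including the zero mode, yields
\[
\E\big[H\,\big((E_\delta\psi)(0)+(\mathsf P\bar\partial\hat W)(0)\big)\big]=\frac k{2L^3}\sum_p\mathsf P(p)^2\;\E|\psi(0)|^{k-2}\lesssim gY^{k-2}.
\]
By H\"older's inequality and translation invariance, $\operatorname{Re}\E[H(\psi(0)-\psi(x))]\ge0$ for all $x$. The term with the difference Laplacian $E_\delta$ thus has nonnegative real part, also in the limit $\delta=0$. Together with \eqref{eq:force}, this gives
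\[
\tfrac18\min\{Y,h\}^2\,Y^k\le\E\big[\min\{|\psi(0)|,h\}^2|\psi(0)|^k\big]\lesssim Y^{k-2}+h^2\big(g^\eta h+g^{1/15}Y\big)Y^{k-1}.
\]
If $Y\ge g^{\eta/4}h$, it follows that $g^{\eta/2}h^2\lesssim1+g^{3\eta/4}h^2$, which is false for small $g$. Hence $X\lesssim g^{\eta/4}h$, and \eqref{eq:bern} completes the proof.
\end{proof}

\begin{proposition}\label{prop:step}
Let $w$ be $g$-admissible, and let $A$ be a source supported in $\{|p|\le1/B\}$. Let $\mathcal E$ be an event that depends only on these modes. Denote by $A'$ and $\mathcal E'$ their rescaled versions. Then
\begin{align*}
\log\cZ_L(w,A)&=\log\cZ_{L/B}(w',A')-L^3e(w)+O(g^2),\\
\nu_L(w,A)(\mathcal E)&=(1+O(g^2))\,\nu_{L/B}(w',A')(\mathcal E')+O(g^\infty).
\end{align*}
On the right sides, $g$ and $\delta$ are replaced by $Bg$ and $\delta/B$.
\end{proposition}
\begin{proof}
We write $\phi=\phi'+\zeta$, with reference measure $\G_{\cC'}\otimes\G_\Gamma$. The fields $\phi$ and $\phi'$ have the same modes for $|p|\le1/B$. Conditionally on $\phi$, the field $\phi'$ is the sum of $(\cC'/\cC)\phi=\chi(Bp)\phi$ and a centered Gaussian field with covariance at most $\Gamma$. By Lemma~\ref{lem:large} and \eqref{eq:bern}, the event $\|\phi'\|_\infty\le B^{-1/2}(Bg)^{-\eps}$ has overwhelming probability. On this event Lemma~\ref{lem:gauss} evaluates the integral over $\zeta$. After rescaling, the event becomes the constraint in $\cZ_{L/B}$.
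\end{proof}

The volume in \eqref{eq:range} is limited, so we have to reduce it as $g$ grows. The following lemma, proved in Appendix~\ref{app:volume}, permits this.

\begin{lemma}\label{lem:volume}
Let $w,\tilde w$ be $g$-admissible and let $A$ be a source. Then $L^{-3}\log[\cZ_L(w,A)/\cZ_L(\tilde w,0)]$ varies by $O(g^9)$ as $L$ ranges over $[g^{-20},g^{-50}]$.
\end{lemma}

\subsection{Universality}

Let $g_n=B^{-n}$. The renormalization map leads from \emph{level} $n$ to level $n-1$. A \emph{starting curve} at level $\bar n$ consists of a mesh $\delta\le g^\eta$ and a $C^1$ curve
\[
w(s)=-s|\phi|^2+\tfrac12g|\phi|^4+y(s),\qquad|s|\le2g,\quad g=g_{\bar n},
\]
in $\mathcal W$, such that
\begin{equation}\label{eq:start}
\|y\|\le g^{1+\eta},\qquad\|\partial_sy\|\le g^\eta,\qquad\|y_j\|\le g^{1+(j-2)/10}\quad(j\ge3).
\end{equation}
From now on, a subscript on $w$, $m$, $\lambda$ or $v$ denotes the level.

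\begin{lemma}\label{lem:orbit}
There is $n_0$ such that every starting curve at a level $\bar n\ge n_0$ has a parameter $s_*$ with the following properties. Let $w_n(r)$ be the orbit of $w(s_*+g_{\bar n}^2r)$. For $n_0\le n\le\bar n$ and $|r|\le1/(2g_n)$, the polynomial $w_n(r)$ is $g_n$-admissible, and
\begin{gather}
m_n(r)=rg_n^2\big(1+O(g_n^\eta)\big)+O(ng_n^2),\label{eq:mass}\\
g_n^{-3}\,|e(w_n(r))-e(w_n(0))|\lesssim|r|g_n^\eta+r^2g_n.\label{eq:vac}
\end{gather}
Along every sequence of starting curves with $\bar n\to\infty$, $w_n(r)$ converges uniformly in $r$. The limit does not depend on the sequence and satisfies
\begin{equation}\label{eq:limit}
|\lambda_n-g_n|+\|v_n\|\lesssim g_n^2.
\end{equation}
\end{lemma}
\begin{proof}
As long as an orbit is admissible, $\|Q(w_n)\|\lesssim g_n^2$. The quantity $x_n=(|\lambda_n-g_n|+\|v_n\|)/g_n$ thus satisfies $x_{n-1}\le x_n+Cg_n$, and we find
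\begin{equation}\label{eq:rec}
x_n\le g_{\bar n}^\eta+Cg_n,\qquad m_{n-1}=B^2m_n+O(g_n^2).
\end{equation}
For large $n_0$, admissibility can therefore only fail through the condition $|m_n|\le g_n$.

Suppose that $s\mapsto m_n$ maps an interval onto $[-g_n,g_n]$. By \eqref{eq:rec}, $m_{n-1}$ maps a subinterval onto $[-g_{n-1},g_{n-1}]$. By induction, there is $s_*$ whose orbit is admissible and ends with $m_{n_0}=0$. Solving \eqref{eq:rec} backwards gives $m_n(0)=O(ng_n^2)$, and in particular $|s_*|\le2g_{\bar n}^{1+\eta}$.

The derivative $d_n=g_n^{-2}\partial_rw_n$ satisfies $d_{n-1}=B^{-2}S_Bd_n+O(g_n\|d_n\|)$. The operator $B^{-2}S_B$ has norm one and fixes $|\phi|^2$. Hence
\begin{equation}\label{eq:der}
\partial_rw_n(r)=g_n^2\big(-|\phi|^2+O(g_n^\eta)\big).
\end{equation}
This gives \eqref{eq:mass} and, level by level, admissibility for $|r|\le1/(2g_n)$. We now know that $w_n(r)=\frac12g_n|\phi|^4+O(g_n^{1+\eta}+|r|g_n^2)$. With \eqref{eq:orth} and \eqref{eq:der} we get $|\partial_re(w_n(r))|\lesssim g_n^2(g_n^{1+\eta}+|r|g_n^2)$, which proves \eqref{eq:vac}.

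Consider two starting curves, at levels $\bar n$ and $\bar n'\ge\bar n$. Let $\Delta_n(r)$ be the difference of their orbits, and $X=\max_{n_0\le n\le\bar n}\|\Delta_n(0)\|/g_n$. Both meshes are at most $g_{\bar n}^\eta$. At $r=0$, the two values of $Q$ at level $n$ thus differ by $O(g_n^2(X+g_{\bar n}^\eta))$. We sum the recursions for $\lambda$ and $v$ starting from level $\bar n$, and the recursion for $m$ starting from level $n_0$, where both masses vanish. This gives
\[
X\le4g_{\bar n}^\eta+Cg_{n_0}(X+g_{\bar n}^\eta),
\]
so $X\lesssim g_{\bar n}^\eta$. By \eqref{eq:der}, $\|\Delta_k(r)\|\lesssim g_{\bar n}^\eta+|r|g_k^{2+\eta}$ at every level $k\ge n$. We iterate the bound $\|\Delta_{j-1}\|\le(B^2+Cg_j)\|\Delta_j\|+Cg_{\bar n}^\eta$ from level $k$ to level $n$ and obtain
\[
\limsup_{\bar n\to\infty}\ \sup_r\|\Delta_n(r)\|\lesssim g_ng_k^\eta.
\]
Since $k$ is arbitrary, the orbits converge to a common limit. Finally, \eqref{eq:limit} follows from \eqref{eq:rec}.
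\end{proof}

At level $n$ we use the torus of side $L=\ell/g_n$. Let $\nu_n$ be the law of $\Phi(x)=g_n^{-1/2}\phi(x/g_n)$ under $\nu_L(w_n(r),0)$. We also define $\ell_n=g_n^{-20}$ and
\[
\Psi_n(r,\ell)=\frac1{\ell^3}\log\frac{\cZ_{\ell/g_n}(w_n(r),0)}{\cZ_{\ell/g_n}(w_n(0),0)}-\sum_{k=n+1}^{\bar n}\frac{e(w_k(r))-e(w_k(0))}{g_k^3}.
\]

\begin{proposition}\label{prop:univ}
Along every sequence of starting curves with $\bar n\to\infty$, the following limits exist locally uniformly in $r$ and do not depend on the sequence.
\begin{enumerate}
\item For fixed $\ell$, the Fourier coefficients under $\nu_{\bar n}$ converge in law and with all moments. Call the limit $\nu_{\ell,r}$.
\item $P_\ell(r)=\lim\Psi_{\bar n}(r,\ell)$ and $P(r)=\lim\Psi_{\bar n}(r,\ell_{\bar n})$.
\end{enumerate}
Moreover, $P_\ell\to P$ as $\ell\to\infty$. Both $P_\ell(r)/|r|$ and $P(r)/|r|$ tend to infinity along $r=\pm B^n/2$, $n\to\infty$.
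\end{proposition}
\begin{proof}
For fixed $n$ and $\ell$, the measure $\nu_n$ is finite-dimensional, and it converges in total variation by Lemma~\ref{lem:orbit}. By \eqref{eq:vac} and dominated convergence, $\Psi_n(r,\ell)$ converges as well. Fix $\ell$ and an event $\mathcal E$ that depends on finitely many modes. For large $n\le\bar n$, Proposition~\ref{prop:step} gives
\begin{equation}\label{eq:iter}
\nu_{\bar n}(\mathcal E)=(1+O(g_n^2))\,\nu_n(\mathcal E)+O(g_n^\infty),\qquad|\Psi_{\bar n}(r,\ell)-\Psi_n(r,\ell)|\lesssim g_n^2\ell^{-3}.
\end{equation}
Letting first $\bar n$ and then $n$ tend to infinity proves the convergence in law and the existence of $P_\ell$. The event $|\hat\Phi(p)|>\ell^{3/2}/g_n$ has $\nu_n$-measure zero, hence $\nu_{\bar n}$-measure $O(g_n^\infty)$. So all moments are bounded, and they converge.

For large volumes, we use Lemma~\ref{lem:volume} at each level $k$ to pass from $\min\{\ell,\ell_k\}$ to $\min\{\ell,\ell_{k-1}\}$. This changes $\Psi_k$ by $O(g_k^6)$. We then apply Proposition~\ref{prop:step}. The result is
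\begin{equation}\label{eq:shrink}
|\Psi_{\bar n}(r,\ell)-\Psi_n(r,\ell_n)|\lesssim g_n^6\qquad\text{for }\ell_n\le\ell\le\ell_{\bar n}.
\end{equation}
This proves the existence of $P$, and that $P_\ell\to P$.

For the last claim we use the limiting orbit. Let $g=g_n$, $r=\pm1/(2g)$ and $L=\ell/g$, where $\ell$ is fixed or equals $\ell_n$. By \eqref{eq:iter} and \eqref{eq:shrink}, it suffices to show $\Psi_n(r,\ell)\gtrsim g^{-3/2}$ for large $n$. The sum in $\Psi_n$ is $O(1/g)$ by \eqref{eq:vac}. For the denominator, we apply Proposition~\ref{prop:step} down to level $k=\lceil n/2\rceil$, which \eqref{eq:range} allows. We use $|e(w_j)|\lesssim g_j^2$, and bound the potential at level $k$ by its supremum. This gives
\[
\ell^{-3}\log\cZ_L(w_n(0),0)\le C\big(g^{-1}+g_k^{-2-4\eps}\big)\le Cg^{-1-2\eps}.
\]
For the numerator, let $\kappa=|m_n(r)|=(1/2+o(1))g$. We apply Jensen's inequality to the Gaussian probability measure proportional to $\exp(-\kappa\int_\Lambda\wick{|\phi-u|^2})\de\G_\cC$, with a constant $u$. Under this measure the constraint holds w.o.p., and the covariance kernel differs from $\check\cC(x)$ by $O(g^{1/2}+\langle x\rangle/L)$. The logarithm of its normalization is
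\[
\sum_{p\ne0}\big(\kappa\cC(p)-\log(1+\kappa\cC(p))\big)+O(gL^2+\log L)\gtrsim L^3g^{3/2}.
\]
If $r<0$ we take $u=0$. By \eqref{eq:limit}, the remaining term in Jensen's inequality is $O(L^3g^2)$. If $r>0$ we take $u^2=1/2$, and this term equals $L^3g(1/8+o(1))$. In both cases $\ell^{-3}\log\cZ_L(w_n(r),0)\gtrsim g^{-3/2}$.
\end{proof}

\section{Proof of Proposition~\ref{prop:classical} and Theorems~\ref{thm:state} and \ref{thm:pressure}}\label{sec:proof}

We show that the Bose gas and the lattice model both give starting curves. Their level $\bar n$ is defined by $g=g_{\bar n}=b/\xi$.

\subsection{The first step for the Bose gas}

Up to a factor independent of $\mu$, the measure $\exp(\int_\Lambda\mathsf t)\de\G_{\chi_b}$ equals $\G_{\cC_0}$, with
\[
\cC_0(p)=\frac{\chi_b(p)}{1-\chi_b(p)e^{-p^2}}.
\]
By Proposition~\ref{prop:action}, the remaining potential is $\int_\Lambda((1-z)\mathsf t+z^2\mathsf u+y)$. We Wick order it with respect to $\cC_0$. The contraction of $J_s(0)$ with $\overline{J_{1-s}(0)}$ equals $\rc+O(\fa^\infty)$, and $\int_\Lambda\overline{J_{1-s}}J_s=\int_\Lambda\mathsf t$. After changing $y$ by $O(\fa^\infty)$, the potential becomes $\int_\Lambda w^{\mathrm B}$ with
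\begin{gather*}
w^{\mathrm B}=\mathsf c-\sigma\,\wick{\mathsf t}_{\cC_0}+z^2\,\wick{\mathsf u}_{\cC_0}+y,\\
\mathsf c=(1-z)\rc+8\pi\fa z^2\rc^2,\qquad\sigma=z-1-16\pi\fa z^2\rc.
\end{gather*}
Note that $\partial_\mu\mathsf c=-\rc(1+\sigma)$.

Let $\cC_1(p)=\chi(bp)/p^2$ and $\Gamma_0=\cC_0-\cC_1$. Since $1-e^{-p^2}\le p^2$, the multiplier $\Gamma_0$ is nonnegative. It is smooth, also at $p=0$. Lemma~\ref{lem:gauss} applies to it, with $\fa$ in place of $g$ and $M=b^C$. As in \eqref{eq:map}, we write
\[
\mathcal R_{\Gamma_0}w^{\mathrm B}=e_0(\mu)+\wick{\tilde w}_{\cC_1},
\]
and delete the terms of degree larger than $2D$. We then put
\[
w(s)=S_b\tilde w,\qquad s=b^2(\mu-16\pi\fa\rc).
\]
For $|s|\le2g$ we have $0<\mu<3\fa$, $\sigma=s/b^2+O(\fa^2)$ and $\partial_\mu\sigma=1+O(\fa)$. Proposition~\ref{prop:action} and the choice of $\eta$ give
\begin{equation}\label{eq:first}
w(s)=-\sigma S_b\mathsf t+S_b\mathsf u+O(\fa^{26/25}),\qquad\partial_sw=-b^{-2}S_b\mathsf t+O(\fa b^C).
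\end{equation}
By \eqref{eq:irr}, $S_b\mathsf t=b^2|\phi|^2+O(1)$ and $S_b\mathsf u=\frac12g|\phi|^4+O(\fa)$, where the errors have no $m$-component. Since $1/b\ll g^\eta$, the first two conditions in \eqref{eq:start} hold. As in \eqref{eq:degree}, the terms of degree $2j\ge6$ are $O(b^C\fa^{1+(j-2)/6})$. This gives the third condition, and shows that the deleted terms contribute $O(\fa^2)$. So $w(s)$ is a starting curve with mesh zero.

We define $\mu_*=16\pi\fa\rc+s_*/b^2$. Then $s=s_*+g^2r$ corresponds to $\mu=\mu_*+r\xi^{-2}$. For bounded $r$, comparing the $m$-component of \eqref{eq:first} with \eqref{eq:mass} gives $\sigma=O(\fa^{26/25})$. By the argument for \eqref{eq:orth}, $e_0$ contains no term bilinear in $\mathsf t$ and $\mathsf u$. Hence
\begin{equation}\label{eq:density}
\partial_\mu e_0=-\rc+O\big(b^C(|\sigma|+\fa^{21/20})\big)=-\rc+o(\fa).
\end{equation}

Let $L=\ell\xi$, where $\ell$ is fixed or equals $\ell_{\bar n}$. We repeat the proof of Proposition~\ref{prop:step}, with \eqref{eq:Jbound} in place of Lemma~\ref{lem:large}. Given $J$, the field $\phi'$ is the sum of
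\[
(\cC_1/\cC_0)J=\chi(bp)\int_0^1e^{s\Delta}J\de s
\]
and a centered Gaussian field with covariance at most $\Gamma_0$. Thus $\|\phi'\|_\infty\lesssim b^2\ll b^{-1/2}g^{-\eps}$ w.o.p. Lemma~\ref{lem:gauss} gives
\[
\log Z_L(\mu)=\text{const}-L^3e_0(\mu)+\log\cZ_{L/b}(w(s),0)+O(\fa^2),
\]
with a constant independent of $\mu$. With \eqref{eq:density}, we conclude that
\begin{equation}\label{eq:logZ}
\frac1{\ell^3}\log\frac{Z_L(\mu_*+r\xi^{-2})}{Z_L(\mu_*)}=\xi\rc r+\Psi_{\bar n}(r,\ell)+o(1),
\end{equation}
locally uniformly in $r$.

The same argument shows that the law of $\xi^{1/2}\phi'(\xi\,\cdot)$ is $(1+O(\fa^2))\nu_{\bar n}$ plus a measure of mass $O(\fa^\infty)$. By \eqref{eq:Jbound}, the latter does not affect the limits of moments. For fixed $p$, the coefficient $\hat\phi'(p/\xi)$ equals $(1+O(\xi^{-2}))\hat J(p/\xi)$ plus a Gaussian variable of bounded variance. For fixed $\ell$ we therefore have, locally uniformly in $r$:
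\begin{equation}\label{eq:moments}
\text{the moments of }\xi^{-1}\hat J(p/\xi)\text{ converge to those of }\hat\Phi(p)\text{ under }\nu_{\ell,r}.
\end{equation}

\subsection{The first step for the lattice model}

In \eqref{eq:lattice} we put $\xi=1/\delta$, $L=\ell\xi$, $\mu=\delta^2m$ and $J(x)=\delta^{1/2}\Phi(\delta x)$. Then $J$ lives on the unit lattice, with covariance $1/E_1$ and potential $\sum_x(\frac\delta2|J(x)|^4-\mu|J(x)|^2)$. Let $|\mu|\lesssim\delta$. Gaussian domination \cite{FSS} states that
\begin{equation}\label{eq:GD}
\E\exp\big(2\operatorname{Re}\langle f,J\rangle\big)\le\exp\langle f,E_1^{-1}f\rangle\qquad\text{if }\sum_xf(x)=0.
\end{equation}
Hence $J(x)-J_{\mathrm{av}}$ has bounded moments, where $J_{\mathrm{av}}$ is the spatial average. The potential is at least $\delta L^3(|J_{\mathrm{av}}|^4/4-C)$. By Jensen's inequality, the integral over $|J_{\mathrm{av}}|\le1$ and the normalized Gaussian measure of the other modes is at least $e^{-C\delta L^3}$. So $J_{\mathrm{av}}$ has bounded moments too, and \eqref{eq:Jbound} holds.

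We repeat the previous subsection with $\cC_0=1/E_1$ and $\cC_1=\chi(bp)/E_1$, and with $\delta$ in place of $8\pi\fa$. The potential is now exactly
\[
\mathsf c-\sigma\,\wick{|J|^2}_{\cC_0}+\tfrac\delta2\,\wick{|J|^4}_{\cC_0},\qquad\mathsf c=\delta I_1^2-\mu I_1,\qquad\sigma=\mu-2\delta I_1.
\]
We use the lattice version of Lemma~\ref{lem:gauss}, and regard $\phi'$ as a trigonometric polynomial on $\Lambda$. Its modes satisfy $|p|\le2/b$. For polynomials in $\phi'$ of bounded degree, the sum over the lattice therefore equals the integral over $\Lambda$. We obtain a starting curve with mesh $1/b$ and parameter $s=b^2\sigma$. The statements \eqref{eq:logZ}, with $I_1$ in place of $\rc$, and \eqref{eq:moments} follow as before, as does the convergence in law. We set $m_\delta=\xi^2\mu_*$.

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:classical}]
By the previous subsection, the limits exist and coincide with those in Proposition~\ref{prop:univ}. The functions $P_\ell$ and $P$ are convex, so their superlinear growth along $r=\pm B^n/2$ extends to all $r$. The function $\exp(\ell^3P_\ell)$ is a finite pointwise limit of moment generating functions on $\R$. It is therefore the moment generating function of a probability measure, which is not a point mass because $P_\ell$ is superlinear. Hence $P_\ell$ is smooth and strictly convex, and $P_\ell'$ is onto.
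\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:state}]
The left side of \eqref{eq:logZ} is convex in $r$, so we may differentiate the limit. This gives $\xi(L^{-3}\tr[\mathcal NG]-\rc)\to P_\ell'(r)$. The chemical potential in the theorem thus equals $\mu_*+r\xi^{-2}$ with $r\to r_\ell(\theta)$. By \eqref{eq:moments}, the anti-normally ordered moments of the operators $\xi^{-1}a_{p/\xi}$ converge to the moments of $\nu_{\ell,r_\ell(\theta)}$. The commutators of these operators with their adjoints are $O(\xi^{-2})$, so the ordering does not matter in the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pressure}]
We use \eqref{eq:logZ} with $\ell=\ell_{\bar n}$, so that $\fa^{-12}\le L\le\fa^{-50}$. By Lemma~\ref{lem:finite} below, $L^{-3}\log Z_L$ differs from the pressure by $O(\fa^4)=o(\xi^{-3})$. Proposition~\ref{prop:univ} now gives \eqref{eq:mainp}, and convexity gives \eqref{eq:eos}. Since $p$ is convex in $\mu$ and $P$ is superlinear, the supremum defining $f$ is attained at a bounded value of $r$ when $\theta$ is bounded. This proves \eqref{eq:mainf}.
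\end{proof}

\section{Proof of Theorem~\ref{thm:shift}}\label{sec:shift}

\subsection{The sum rule}

Let $\mathsf S_\ell(p)=\int|\hat\Phi(p)|^2\de\nu_{\ell,r_\ell(\theta)}$. By Theorem~\ref{thm:state}, $M_\ell(\theta)=\ell^{-3}\mathsf S_\ell(0)$. On the lattice, \eqref{eq:GD} gives $\E|\hat\Phi(p)|^2\le1/E_\delta(p)$ for $p\ne0$. We also have
\[
I_\delta-\ell^{-3}\sum_{p\ne0}E_\delta(p)^{-1}=O(1/\ell),
\]
uniformly in $\delta$. Indeed, the left side is a time integral of a difference of heat kernels, and the integrand is $O(\min\{\ell^{-3},t^{-3/2}\})$. Parseval's identity, the relation $\E|\Phi(x)|^2=I_\delta+\theta$ and Fatou's lemma yield
\begin{equation}\label{eq:sumrule}
M_\ell(\theta)\ge\theta-\frac C\ell+\frac1{\ell^3}\sum_{p\ne0}\big(p^{-2}-\mathsf S_\ell(p)\big).
\end{equation}
All terms of the sum are nonnegative, which proves the first claim.

We have to bound the last term in \eqref{eq:sumrule} from below, uniformly in large $\ell$ and in $|\theta|\le1$. For these parameters, $r=r_\ell(\theta)$ stays in a bounded set by Proposition~\ref{prop:classical}. All estimates below are uniform on this set. The idea is that the self-energy grows logarithmically at large momenta, and so cannot vanish identically.

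Let $\varphi$ be a real radial Schwartz function with $\varphi(0)=1$ and Fourier support in $\{1/2\le|p|\le1\}$. For a small constant $\kappa>0$, we define $f$ by $\check f(x)=\varphi(\kappa x)-\varphi(\kappa x/2)$. At a large level $n$ of the limiting orbit, we put
\[
g=g_n,\qquad L=\ell_n/g,\qquad A_0=\sum_p|p|^4f(p)|\hat\phi(p)|^2,\qquad A=g^3A_0.
\]
Then $A$ is a source. We denote by $\E^A$ the expectation for $\nu_L(w_n(r),A)$.

\subsection{The self-energy at large momenta}

\begin{lemma}\label{lem:sunset}
There is $c>0$ such that, for sufficiently small $\kappa$ and all sufficiently large $n$,
\[
L^{-3}\,\E^AA_0\le(2\pi)^{-3}\int p^2f(p)\de p-cg^2.
\]
\end{lemma}
\begin{proof}
Let $W=\int_\Lambda\wick{w_n(r)}-A$. Under $\E^A$ we may integrate polynomials by parts, up to errors $O(g^\infty)$. To see this, insert a Lipschitz function of $\|\phi\|_\infty$ that equals $1$ below $h/2$ and $0$ above $h$, and use Lemma~\ref{lem:large}.

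We first claim that, as $n\to\infty$, the joint moments of the variables $\phi(x)$ converge to those of the Gaussian field on $\R^3$ with covariance $\cC=\chi/p^2$. We absorb $A$ into $w_n(r)$, which changes $v_n$ by $O_\kappa(g^3)$. By \eqref{eq:mass}, \eqref{eq:limit} and the recursions leading to \eqref{eq:rec}, the new orbit stays admissible for $j=\lfloor n/4\rfloor$ steps. Condition \eqref{eq:range} also persists. Let $\mathsf P=\chi(2B^jp)$. Proposition~\ref{prop:step}, applied $j$ times, shows that $\|\mathsf P\phi\|_\infty\lesssim B^{-j/2}h=o(1)$ w.o.p. For the field $(1-\mathsf P)\phi$, integration by parts gives Wick's recursion for the moments. As in \eqref{eq:ibp}, the error is a lower moment times $O(B^{2j}gh^3)=o(1)$. The claim follows by induction on the order.

On the support of $f$ we have $\cC^{-1}=p^2$. Let $\mathcal D_p=p^2\hat\phi(p)+\bar\partial_pW$. Integration by parts gives $\E^A[\overline{\hat\phi(p)}\,\mathcal D_p]=1$ and $\E^A|\mathcal D_p|^2=p^2+\E^A\partial_p\bar\partial_pW$, up to negligible errors. Therefore
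\begin{equation}\label{eq:SD}
|p|^4\,\E^A|\hat\phi(p)|^2-p^2=\E^A|\bar\partial_pW|^2-\E^A\partial_p\bar\partial_pW+O(g^\infty).
\end{equation}
We multiply by $L^{-3}f(p)$ and sum over $p$.

The terms $\wick{|\phi|^2}$ and $\wick{|\phi|^4}$ contribute a constant to $\E^A\partial_p\bar\partial_pW$. By \eqref{eq:limit} and the claim, the other terms contribute a constant plus $O(g^2|p|)+O_\kappa(g^3)$. Constants drop out up to $O(g^\infty)$, because $\check f(0)=0$. The second term on the right side of \eqref{eq:SD} thus gives $O(\kappa g^2)+o(g^2)$, with an implied constant independent of $\kappa$.

Next, $\bar\partial_xW=g\,\wick{|\phi(x)|^2\phi(x)}+O(ng^2)$ in $L^2(\E^A)$. By the claim and dominated convergence, the first term gives
\[
\int_{\R^3}\check f(x)\,\E^A\big[\bar\partial_xW\,\overline{\bar\partial_{x'}W}\big]_{x'=0}\de x=g^2\Big(2\int\check f(x)\,\check\cC(x)^3\de x+o(1)\Big).
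\]
We have $|\check\cC(x)|\lesssim1/|x|$, and $4\pi|x|\,\check\cC(x)\to1$ at infinity. As $\kappa\to0$, the last integral therefore converges to the Frullani integral
\[
\frac1{16\pi^2}\int_0^\infty\frac{\varphi(s)-\varphi(s/2)}s\de s=-\frac{\log2}{16\pi^2}.
\]
Choosing $\kappa$ small proves the lemma.
\end{proof}

\subsection{Passage to large volumes}

We fix $\kappa$ as in Lemma~\ref{lem:sunset}. In terms of the field at a level $k\ge n$, the form $A$ has the multiplier $g_ng_k^2\,(|\cdot|^4f)(B^{k-n}p)$. For large $n$ it is a source at level $k$, and for $k>n$ it is supported in $\{|p|\le1/B\}$. The proof of \eqref{eq:shrink} thus applies with $A$ inserted in the numerator. Subtracting the two versions, we find for $\ell_n\le\ell\le\ell_{\bar n}$ that
\[
\frac1{\ell^3}\log\int e^A\de\nu_{\bar n}=\frac1{\ell_n^3}\log\frac{\cZ_L(w_n(r),A)}{\cZ_L(w_n(r),0)}+O(g^6).
\]
We apply Jensen's inequality on both sides and let $\bar n\to\infty$. Since $\ell_n^{-3}A=L^{-3}A_0$ and $\hat\Phi(p)=g\hat\phi(gp)$, this gives
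\[
\frac1{\ell^3}\sum_pg^5|p|^4f(gp)\,\mathsf S_\ell(p)\le L^{-3}\,\E^AA_0+O(g^6).
\]
If $\mathsf S_\ell(p)$ is replaced by $p^{-2}$, the left side converges to $(2\pi)^{-3}\int p^2f(p)\de p$ as $\ell\to\infty$. We fix $n$ large and conclude from Lemma~\ref{lem:sunset} that
\[
\liminf_{\ell\to\infty}\frac1{\ell^3}\sum_{p\ne0}g^5|p|^4f(gp)\big(p^{-2}-\mathsf S_\ell(p)\big)\ge\frac c2\,g^2.
\]
The weight $g^5|p|^4f(gp)$ is bounded, and $p^{-2}-\mathsf S_\ell(p)\ge0$. The limit inferior of the last term in \eqref{eq:sumrule} is thus at least a constant $\theta_0>0$, which depends only on the field theory. \qed

\appendix
\begin{center}\huge\textsc{--- Appendix ---}\end{center}

\section{The two-body heat kernel}\label{app:two}

We prove Lemma~\ref{lem:two}. The scattering lengths of $\min\{V,k\}$ increase to $\fa$, so we may assume that $V$ is bounded. Let $\pi_s=p_{2s}$ for $s>0$, and $\pi_s=0$ otherwise. Let $\omega$ be Brownian motion with generator $2\Delta$, started at $x$. We denote by $\tau_0$ its hitting time of $\{|x|\le R\fa\}$, and by $\tau\ge\tau_0$ the time at which it is killed at rate $V$.

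If $d=|x|-R\fa>0$, then $\tau_0$ has the defective density $(R\fa/|x|)\mathsf h_d$. Here $\mathsf h_d(s)=8\pi d\,\pi_s(d)$ is the one-dimensional first passage density. From $\mathsf h_d*\mathsf h_{d'}=\mathsf h_{d+d'}$ we obtain
\begin{equation}\label{eq:explicit}
K_t^0(x,y)=\fa\,\frac{|x|+|y|}{|x||y|}\,\pi_t(|x|+|y|),\qquad\frac1R\,\E\,\pi_{t-\tau_0}(y)=\fa\,\frac{d+|y|}{|x||y|}\,\pi_t(d+|y|).
\end{equation}

The kernel $K_t(x,y)$ is at most the mass of the bridges that hit the ball. Those that hit it before time $t/2$ have mass at most
\[
C\,\mathbb P(\tau_0\le t/2)\,e^{-cy^2}\lesssim\fa|x|^{-1}e^{-c(x^2+y^2)}.
\]
Time reversal completes the proof of \eqref{eq:K1}. By \eqref{eq:explicit}, $K^0_t$ obeys the same bound. This already gives \eqref{eq:K2} if $\min\{|x|,|y|\}\le\fa^{1/10}$.

Let $|x|,|y|\ge\fa^{1/10}$. By the Markov property, $K_t(x,y)=\E\,\pi_{t-\tau}(\omega(\tau)-y)$. On $\R\times\{|u|\le R\fa\}$, the function $(s,u)\mapsto\pi_s(u-y)$ is $O(\fa^{-3/10})$ and has Lipschitz constant $O(\fa^{-1/2})$. The solution of the scattering equation is the probability of never being killed. A path that reaches the ball is thus killed with probability $1/R$. It returns to the ball after time $\tau_0+\fa$ with probability $O(\fa^{1/2})$. Hence
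\[
\Big|K_t(x,y)-\frac1R\,\E\,\pi_{t-\tau_0}(y)\Big|\lesssim\frac\fa{|x|}\big(\fa\cdot\fa^{-1/2}+\fa^{1/2}\fa^{-3/10}\big)\lesssim\fa^{11/10}.
\]
With \eqref{eq:explicit} we get $|K_t-K_t^0|\lesssim\fa^{11/10}$. The geometric mean of this bound and \eqref{eq:K1} gives \eqref{eq:K2}, with a smaller $c$. \qed

\section{Finite-size corrections}\label{app:volume}

\begin{proof}[Proof of Lemma~\ref{lem:volume}]
By the proof of Lemma~\ref{lem:large}, $\cZ_L(w,A)=(1+O(g^\infty))\int e^{-\hat W}\de\G_\cC$, with $\hat W$ in \eqref{eq:mod}. We move the term $gh^2\int_\Lambda|\phi|^2$ into the Gaussian measure. Its normalization cancels in the quotient, so it remains to study
\begin{equation}\label{eq:wn}
L^{-3}\log\E\,e^{-X},\qquad X=\int_\Lambda\big(\mathsf U(\phi)-gh^2|\phi|^2+\mathsf R(\tau_h\phi)\big).
\end{equation}
The integrand is bounded by $1$, and $X$ is Lipschitz on $L^1(\Lambda)$ with constant at most $1$. The field is $\phi=\check K*\mathsf n$, where $\mathsf n$ is periodic white noise and $K^2=\chi/(E_\delta+gh^2\chi)$. The derivatives of $K$ of order $k$ are $O(g^{-1-k})$. Hence $|\check K(x)|\lesssim_kg^{-1}(g|x|)^{-k}$.

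We truncate the kernels of $\mathsf R$ at distance $g^{-2}$, which changes \eqref{eq:wn} by $O(g^9)$. We then truncate $\check K$ at the same distance. This changes $X$ by at most
\[
Y=\int_\Lambda\big|(\check K\mathbf 1_{|x|>g^{-2}})*\mathsf n\big|.
\]
The variable $Y$ has mean $O(g^\infty)L^3$, and Lipschitz constant $O(g^\infty)L^{3/2}$ as a function of $\mathsf n$. Gaussian concentration gives $\log\E\exp(g^{-9}Y)\le L^3$. We apply H\"older's inequality with exponents $g^{-9}$ and $(1-g^9)^{-1}$, and use $|X|\le L^3$. This shows that \eqref{eq:wn} again changes by $O(g^9)$.

The integrand now depends only on the noise within distance $2g^{-2}$. We pack $\Lambda$ with cubes of side $g^{-11}$, separated by corridors of width $5g^{-2}$. They cover all but a fraction $O(g^9)$ of the volume. Their contributions to $X$ are independent, with a law that does not depend on $L$. This proves the lemma.
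\end{proof}

For the Bose gas we use a standard localization argument.

\begin{lemma}\label{lem:finite}
For $|\mu|\le3\fa$ and $L\ge\fa^{-12}$ we have $|L^{-3}\log Z_L(\mu)-p(1,\mu)|\lesssim\fa^4$.
\end{lemma}
\begin{proof}
Let $L,L'\ge\fa^{-12}$, and let $Z^{\mathrm D}\ge1$ be the partition function of a cube of side $L_1=\fa^{-8}$ with Dirichlet boundary conditions. Placing such cubes in the torus at mutual distance at least $1$ gives
\[
(L')^{-3}\log Z_{L'}(\mu)\ge(1-C\fa^4)\,L_1^{-3}\log Z^{\mathrm D}(\mu).
\]
Conversely, we choose at most $(1+C\fa^4)(L/L_1)^3$ functions $\vartheta_i$ on $\Lambda$, each supported in a cube of side $L_1$, with $\sum_i\vartheta_i^2=1$ and $\sum_i|\nabla\vartheta_i|^2\lesssim\fa^8$. The isometry $\psi\mapsto(\vartheta_i\psi)_i$ induces an isometry from the Fock space into the tensor product of the Fock spaces of the cubes. By the IMS formula and $\sum_i\vartheta_i(x)^2\vartheta_i(y)^2\le1$, it pulls the sum of the Dirichlet Hamiltonians back to a form that is at most $\mathcal H+C\fa^8\mathcal N$. The min-max principle gives
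\[
L^{-3}\log Z_L(\mu)\le(1+C\fa^4)\,L_1^{-3}\log Z^{\mathrm D}(\mu+C\fa^8).
\]
By Proposition~\ref{prop:ruelle}, $(L')^{-3}\log Z_{L'}$ and its derivative are bounded for $\mu\le4\fa$. The two inequalities therefore imply $L^{-3}\log Z_L(\mu)\le(L')^{-3}\log Z_{L'}(\mu)+C\fa^4$. We exchange $L$ and $L'$ and let $L'\to\infty$.
\end{proof}

\end{document}
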